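\documentclass[10pt]{article}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{definition}{Definition}

\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\N{{\mathbb N}}
\def\vol{\operatorname{vol}}
\def\cov{\operatorname{covol}}

\begin{document}

\title{Rational points near convex hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We count the rational points of bounded denominator near an arbitrary convex hypersurface in $\R^n$, with no assumption of smoothness or curvature. The error term depends only on the radius of the largest almost flat disc in the hypersurface. A convex hypersurface without facets is shown to satisfy the analogue of Serre's dimension growth bound. The method also gives Huang's bound $\delta Q^n+Q^{n-1+\varepsilon}$ for $C^2$ hypersurfaces, convex or not, with just one non-zero principal curvature.
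\end{abstract}

\section{Introduction}

The distribution of rational points near a hypersurface links metric Diophantine approximation with Diophantine geometry. Let the hypersurface be the graph of a function $f$ over a set $D\subset\R^{n-1}$. One wants to estimate
$$
N_f(Q,\delta)=\#\{(q,a)\in\N\times\Z^{n-1}:\ q\le Q,\ a/q\in D,\ \|qf(a/q)\|<\delta\},
$$
where $\|\cdot\|$ is the distance to the nearest integer. A volume count suggests the order $\delta Q^n$. A rational hyperplane carries about $Q^n$ points however small $\delta$ is, so the hypersurface has to bend. Even a paraboloid carries at least $cQ^{n-1}$ points. The best general bound one can expect is therefore
\begin{equation}\label{goal}
N_f(Q,\delta)\le C\left(\delta Q^n+Q^{n-1+\varepsilon}\right).
\end{equation}

For planar curves with non-vanishing curvature, a nearly optimal upper bound is due to Huxley \cite{Huxley}. Vaughan and Velani \cite{VV} obtained (\ref{goal}) for $C^3$ curves, and Huang \cite{Huang15} gave an asymptotic formula. Matching lower bounds were proved by Beresnevich, Dickinson and Velani \cite{BDV} for curves and by Beresnevich \cite{Ber} for analytic non-degenerate manifolds.

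In higher dimensions, Huang \cite{Huang20} proved (\ref{goal}) for hypersurfaces with non-vanishing Gaussian curvature. His proof iterates Poisson summation and stationary phase, and the number of derivatives it needs grows with $n$. He conjectured that bounds of this kind hold under ``proper curvature conditions'', and it is part of the problem to find these conditions. Letting $\delta\to0$ in (\ref{goal}) gives an analogue of Serre's dimension growth conjecture; for the algebraic case see \cite{Salberger}.

Huang's method was extended to higher codimension by Schindler and Yamagishi \cite{SY}. Srivastava and Technau \cite{ST} treated graphs of homogeneous functions with one isolated flat or rough point, and found that such a point produces an additional term. For general smooth non-degenerate manifolds there are estimates of Beresnevich and Yang \cite{BY} and of Schindler, Srivastava and Technau \cite{SST}, which do not reach the range of (\ref{goal}). To our knowledge, two questions have remained open for $n\ge3$. Is (\ref{goal}) true without the additional smoothness? And what happens when principal curvatures vanish on large sets?

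Here we answer both questions for all convex hypersurfaces. Let $B$ be the unit ball of $\R^{n-1}$, and let $\omega_f(h)$ be the radius of the largest ball on which $f$ lies between two affine functions that differ by the constant $h$.

\medskip\noindent
{\bf Theorem 1.} {\em Let $f:3B\to\R$ be convex and $L$-Lipschitz, and let $D\subset B$ be convex. Then for all $\varepsilon>0$, $Q\ge2$ and $0<\delta\le\frac12$,
$$
\left|N_f(Q,\delta)-\frac2n\vol(D)\,\delta Q^n\right|\le C(n,L,\varepsilon)\left(\frac Q\delta\right)^{\varepsilon}\left(Q^{n-1}+Q^n\,\omega_f\!\left(\frac\delta Q\right)\right).
$$}

In particular, (\ref{goal}) holds as soon as $\omega_f(h)\le C\sqrt h$. This allows edges, vertices, cones and cylinders. Neither of the two error terms can be lowered by a power. We also show that a convex hypersurface without facets carries $O(Q^{n-1+\varepsilon})$ rational points, and that without convexity one non-zero principal curvature and a Lipschitz gradient suffice for (\ref{goal}). In the smooth case with non-vanishing Gaussian curvature, the error terms of \cite{Huang20} are smaller than ours. Our improvement is in the hypotheses.

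The proof uses no Fourier analysis. We cover the graph by the regions of Macbeath \cite{Macbeath}, as in the theory of cap coverings and floating bodies \cite{BL,ELR}, normalize each region by a linear map, and repeat. The resulting lattices are controlled by the height function of Eskin, Margulis and Mozes \cite{EMM}. Rescaled lattices are a standard tool in this subject \cite{BY,KM}. The new point is a normalization, by the shortest axis of each region, under which the height grows only by a logarithmic factor per step, whatever the convex function.

\section{Flatness of functions and covolumes of lattices}

We fix $n\ge2$ and put $r=n-1$ and $m=n+1$. The Euclidean norm of a vector or a multivector is $|\cdot|$, and $B$ is the closed unit ball of $\R^r$. Points of $\R^m$ are written $(q,p,s)\in\R\times\R^r\times\R$. The set $D\subset B$ is always convex, and $L\ge1$. Positive constants $c,C$ depend only on $n$ and $L$, unless further parameters are indicated.

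\begin{definition}
Let $f:3B\to\R$ be continuous and convex, and let $h>0$. The flatness $\omega_f(h)$ is the supremum of the radii of the closed balls $B_0\subset3B$ for which there is an affine function $\lambda$ with $0\le f-\lambda\le h$ on $B_0$.
\end{definition}

\begin{proposition}\label{flat}
(i) For $t\ge1$ we have $\omega_f(th)\le t\,\omega_f(h)$.

\noindent
(ii) Let $\gamma>0$. Suppose that for every ball $y+\varrho B\subset3B$ there is $w\in\varrho B$ with $f(y+w)+f(y-w)-2f(y)\ge\gamma\varrho^2$. Then $\omega_f(h)\le(2h/\gamma)^{1/2}$.
\end{proposition}

\begin{proof}
Let $0\le f-\lambda\le th$ on $B_0$, and let $y_0$ minimize $f-\lambda$ on $B_0$. By convexity, the oscillation of $f-\lambda$ on $y_0+(B_0-y_0)/t$ is at most $h$. This gives (i). If $0\le f-\lambda\le h$ on a ball, the second differences of $f$ in this ball are at most $2h$. This gives (ii).
\end{proof}

Condition (ii) holds if $f(y)-\gamma y_1^2/2$ is convex, hence for every strongly convex function. For $r\ge2$ it also holds for the cone $f(y)=|y|$, with $w\perp y$.

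\subsection{Lattices}

For a lattice $\Lambda$ of rank $k$ in a Euclidean space and $1\le j\le k$, let $d_j(\Lambda)$ be the least covolume of a sublattice of rank $j$. We put $d_0(\Lambda)=1$. A sublattice is primitive if it is the intersection of $\Lambda$ with a subspace.

We use two classical facts. First, $\Lambda$ has a basis with
\begin{equation}\label{reduced}
|b_1|\le\dots\le|b_k|,\qquad |b_1|\cdots|b_k|\le C(k)\,d_k(\Lambda),
\end{equation}
see \cite{Cassels}. Second, primitive sublattices $P,P'$ satisfy \cite[Lemma 5.6]{EMM}
\begin{equation}\label{submod}
d_{i}(\Lambda)\,d_{j}(\Lambda)\le\cov(P)\cov(P'),
\end{equation}
where $i$ is the rank of $P\cap P'$ and $j$ is the rank of $P+P'$.

\section{Main theorems and consequences}

\begin{theorem}\label{T1}
Let $f:3B\to\R$ be convex and $L$-Lipschitz. Then for all $\varepsilon>0$, $Q\ge2$ and $0<\delta\le\frac12$,
$$
\left|N_f(Q,\delta)-\frac2n\vol(D)\,\delta Q^n\right|\le C_\varepsilon\left(\frac Q\delta\right)^{\varepsilon}\left(Q^{n-1}+Q^n\,\omega_f\!\left(\frac\delta Q\right)\right).
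$$
\end{theorem}

Both error terms occur. Take $D=B$. For $f(y)=y_1^2$, the pairs with $q=k^2$ and $k\mid a_1$ give at least $cQ^{n-1}$ points on the graph. For $f(y)=|y_1|^\kappa$ with $\kappa\ge2$, the flatness $\omega_f(h)$ is of order $h^{1/\kappa}$. The pairs with $q|a_1/q|^\kappa<\delta$ then give $N_f(Q,\delta)\ge c_\kappa Q^n\omega_f(\delta/Q)$.

For points on the hypersurface no quantitative information on the flatness is needed.

\begin{theorem}\label{T2}
Let $f:3B\to\R$ be convex and $L$-Lipschitz, and suppose that $f$ is not affine on any non-empty open set. Then for all $\varepsilon>0$ and $Q\ge2$,
$$
\#\{(q,a)\in\N\times\Z^{n-1}:\ q\le Q,\ a/q\in B,\ qf(a/q)\in\Z\}\le C_\varepsilon\,Q^{n-1+\varepsilon}.
$$
\end{theorem}

Bounds of the type of Andrews \cite{Andrews} concern points in convex position. In Theorem \ref{T2} the hypersurface may contain any number of faces of dimension up to $n-2$, and all rational points on these faces are counted.

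The next theorem does not assume convexity.

\begin{theorem}\label{T3}
Let $f:3B\to\R$ be differentiable, with $f$ and $\nabla f$ both $L$-Lipschitz. Suppose that $\partial_e^2f\ge1/L$ almost everywhere, for some unit vector $e$. Then for all $\varepsilon>0$, $Q\ge2$ and $0<\delta\le\frac12$,
$$
\left|N_f(Q,\delta)-\frac2n\vol(D)\,\delta Q^n\right|\le C_\varepsilon\left(\frac Q\delta\right)^{\varepsilon}\left(Q^{n-1}+\delta^{1/2}Q^{n-1/2}\right).
$$
\end{theorem}

The three theorems are proved in Section \ref{proofs}. We first draw some conclusions.

\begin{corollary}\label{C1}
Let $f$ be as in Theorem \ref{T3}, or as in Theorem \ref{T1} with $\omega_f(h)\le L\sqrt h$ for all $h$. Then (\ref{goal}) holds for all $\varepsilon>0$, $Q\ge2$ and $0<\delta\le\frac12$, with a constant $C_\varepsilon$. If $\vol(D)>0$, then
$$
N_f(Q,\delta)\sim\frac2n\vol(D)\,\delta Q^n\qquad(Q\to\infty),
$$
uniformly for $Q^{-1+\varepsilon}\le\delta\le\frac12$.
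\end{corollary}

\begin{proof}
For $\delta\ge1/Q$ the error is at most $C_\varepsilon\delta^{1/2}Q^{n-1/2+\varepsilon/4}$. This is at most $C_\varepsilon(\delta Q^n+Q^{n-1+\varepsilon})$, and it is $o(\delta Q^n)$ if $\delta\ge Q^{-1+\varepsilon}$. For $\delta<1/Q$ we use $N_f(Q,\delta)\le N_f(Q,1/Q)$.
\end{proof}

An invertible affine map with rational coefficients changes denominators and distances by bounded factors. The upper bounds therefore pass, by a finite covering, from graphs to compact hypersurfaces. Thus the boundary of a convex body without faces of dimension $n-1$ contains $O(Q^{n-1+\varepsilon})$ rational points of denominator at most $Q$. Likewise, (\ref{goal}) holds on every compact piece of a $C^2$ hypersurface whose second fundamental form is nowhere zero.

The usual covering argument (see \cite{VV,Huang20}) gives a convergence theorem of Khintchine--Jarn\'ik type.

\begin{corollary}
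Let $f$ be as in Corollary \ref{C1} and let $\frac{n-1}2<\sigma\le n-1$. Let $\theta:\N\to(0,\infty)$ be non-increasing with $\sum_q q^{n}(\theta(q)/q)^{\sigma+1}<\infty$. Then the set of $y\in\frac12B$ such that
$$
\max\left(\|qy_1\|,\dots,\|qy_{n-1}\|,\|qf(y)\|\right)<\theta(q)
$$
for infinitely many $q$ has $\sigma$-dimensional Hausdorff measure zero.
\end{corollary}

\begin{proof}
Since $\sigma>\frac{n-1}2$, the series still converges when $\theta(q)$ is replaced by $\max(\theta(q),q^{-1+\varepsilon})$ with $\varepsilon$ small. Note that $\theta(q)\to0$. Let $t$ be large. By Corollary \ref{C1}, the points $y$ with a solution $q\in[2^t,2^{t+1})$ are covered by $N_f(2^{t+1},C\theta(2^t))\le C_\varepsilon\theta(2^t)2^{tn}$ balls of radius $C\theta(2^t)2^{-t}$; here $D=B$. The series $\sum_t\theta(2^t)^{\sigma+1}2^{t(n-\sigma)}$ converges by monotonicity, and the Hausdorff--Cantelli lemma applies.
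\end{proof}

\section{Proof of the theorems}\label{proofs}

The argument rests on five lemmas. The first is a familiar lattice point estimate.

\begin{lemma}\label{count}
Let $\Lambda$ be a lattice of full rank in a Euclidean space of dimension $k\le m$. Let $B_X$ be the ball of radius $X$ about $0$ in this space.

\noindent
(i) We have
$$
\#(\Lambda\cap B_X)+\frac{\vol(B_X)}{d_k(\Lambda)}\le C\max_{0\le j\le k}\frac{X^j}{d_j(\Lambda)}.
$$
(ii) Let $M\ge1$ and let $\Omega\subset B_X$ satisfy $\vol(\partial\Omega+B_t)\le MX^{k-1}t$ for $0<t\le X$. Then
$$
\left|\#(\Lambda\cap\Omega)-\frac{\vol(\Omega)}{d_k(\Lambda)}\right|\le CM\max_{0\le j<k}\frac{X^j}{d_j(\Lambda)}.
$$
\end{lemma}

\begin{proof}
Take a basis as in (\ref{reduced}). By Cramer's rule, the $i$-th coordinate of a point of $B_X$ is at most $CX/|b_i|$ in absolute value. So the left side of (i) is at most $C\prod_i(1+X/|b_i|)$. As $d_j(\Lambda)\le|b_1|\cdots|b_j|$, this proves (i).

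If $k|b_k|>X$, the last factor of the product is bounded, and (ii) follows. If $k|b_k|\le X$, we tile the space by translates of the fundamental parallelepiped, whose diameter is at most $k|b_k|$. The left side of (ii) is then at most
$$
\frac{\vol(\partial\Omega+B_{k|b_k|})}{d_k(\Lambda)}\le\frac{CMX^{k-1}}{|b_1|\cdots|b_{k-1}|}.
$$
\end{proof}

The hypothesis of (ii) holds with $M\le CM_0$ if $\partial\Omega$ is covered by $M_0$ sets, each of which is the boundary of a convex set or the graph of a $C$-Lipschitz function.

We work with two classes of functions $g:3B\to\R$ with $g(0)=0$.
\begin{itemize}
\item $\mathcal C$ consists of the convex $1$-Lipschitz functions.
\item $\mathcal S$ consists of the differentiable functions with $|\nabla g(0)|\le1$, with $1$-Lipschitz gradient, and with $\partial_e^2g\ge L^{-2}$ almost everywhere for some unit vector $e$.
\end{itemize}
In both cases $g$ is $4$-Lipschitz. For a unit vector $\xi=(\xi_0,\xi',\xi_*)\in\R\times\R^r\times\R$ we put
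$$
x(y)=(1,y,g(y)),\qquad\psi_\xi(y)=\langle\xi,x(y)\rangle.
$$
From now on $0<\eta\le\frac1{16}$. Constants that depend on $\eta$ are written $C_\eta$.

\begin{lemma}\label{transversal}
Let $g\in\mathcal C\cup\mathcal S$ and $|\xi_*|\le\frac1{80}$. Then
$$
\int_{2B}\frac{dy}{\max(\eta,|\psi_\xi(y)|)}\le C\log\frac1\eta.
$$
\end{lemma}

\begin{proof}
If $|\xi'|\ge\frac1{10}$, then $\psi_\xi$ increases at rate at least $\frac1{20}$ in the direction of $\xi'$. Hence $\vol\{y\in2B:|\psi_\xi(y)|\le w\}\le Cw$ for all $w>0$, which gives the bound. Otherwise $|\xi_0|>0.99$ and $|\psi_\xi|\ge\frac12$ on $2B$.
\end{proof}

Given $y_i\in B$, $\pi_i\in\R^r$ and an invertible linear map $A_i$ of $\R^r$, we define
\begin{align*}
g_i(z)&=\frac{g(y_i+A_iz)-g(y_i)-\langle\pi_i,A_iz\rangle}\eta,\\
\Gamma_i(q,p,s)&=\left(q,\ A_i^{-1}(p-qy_i),\ \frac{s-qg(y_i)-\langle\pi_i,p-qy_i\rangle}\eta\right).
\end{align*}
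Then $\Gamma_i$ is linear and
\begin{equation}\label{graph}
\Gamma_i\,x(y_i+A_iz)=(1,z,g_i(z)).
\end{equation}
We denote the smallest singular value of $A_i$ by $\ell_i$ and put $W_i(\xi)=|(\Gamma_i^{-1})^{T}\xi|$.

\begin{lemma}\label{cover}
Let $g$ belong to $\mathcal C$ or to $\mathcal S$. There is a finite family $(y_i,\pi_i,A_i)$ with the following properties.

\noindent
(i) The ellipsoids $E_i=y_i+A_iB$ cover $B$. We have $|\pi_i|\le2$, the singular values of $A_i$ lie in $[c\eta,\frac14]$, and the restriction of $g_i$ to $3B$ belongs to the same class as $g$.

\noindent
(ii) There are pairwise disjoint sets $S_i\subset E_i$ with $\vol(S_i)\ge c|\det A_i|$. In particular the family has at most $C_\eta$ members.

\noindent
(iii) $\displaystyle\sum_i\frac{\eta\,|\det A_i|}{\ell_i^2}\le C\log\frac1\eta$.

\noindent
(iv) For every unit vector $\xi$, $\displaystyle\ \sum_i\frac{\eta\,|\det A_i|}{\ell_i\,W_i(\xi)}\le C\log^2\frac1\eta$.
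\end{lemma}

Property (iii) is a relative of the estimates for the rolling function of a convex body in \cite{SW}.

\begin{proof}
We begin with a remark on both classes. Once (i) and (ii) hold, we have $\|\Gamma_i\|\le C/\eta$, and by (\ref{graph}) $|\Gamma_ix(y)|\le C$ on $E_i$. Thus
\begin{equation}\label{Wlower}
\max(\eta,|\psi_\xi(y)|)\le C\,W_i(\xi)\qquad(y\in E_i).
\end{equation}
As $\eta/\ell_i\le C$ and $E_i\subset2B$, Lemma \ref{transversal} gives (iv) when $|\xi_*|\le\frac1{80}$. So in (iv) we may assume $|\xi_*|>\frac1{80}$.

\medskip\noindent
{\em The class $\mathcal S$.} Let $\{y_i\}$ be a maximal $\sqrt\eta$-separated subset of $B$. Put $A_i=\sqrt\eta\,\mathrm{Id}$ and $\pi_i=\nabla g(y_i)$, and let $S_i$ be the open ball of radius $\sqrt\eta/2$ about $y_i$. Then (i), (ii) and (iii) are immediate. On each line parallel to $e$, one of $\pm\psi_\xi$ has second derivative at least $c$. Hence $\vol\{y\in2B:|\psi_\xi|\le w\}\le C\sqrt w$. By (\ref{Wlower}), the sum in (iv) is at most
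$$
C\sqrt\eta\int_{2B}\frac{dy}{\max(\eta,|\psi_\xi(y)|)}\le C.
$$

\medskip\noindent
{\em The class $\mathcal C$: construction.} For $y\in2B$ let
$$
\varphi_y(w)=g(y+w)+g(y-w)-2g(y),\qquad T(y)=\{w\in B:\ \varphi_y(w)\le\eta\}.
$$
Up to the truncation by $B$, the set $y+T(y)$ is the projection of a Macbeath region of the epigraph of $g$. The function $\varphi_y$ is even and convex, and $0\le\varphi_y(w)\le2|w|$. So $T(y)$ is a symmetric convex body containing $\frac\eta2B$.

Let $\pi$ be a subgradient of $g$ at $y$, and let $G(u)=g(u)-g(y)-\langle\pi,u-y\rangle$. Then $G\ge0$ and $G(y+w)+G(y-w)=\varphi_y(w)$. Therefore
\begin{equation}\label{G}
0\le G\le\eta\qquad\text{on }y+T(y).
\end{equation}
Let $y'\in2B$ with $y'-y\in\frac12T(y)$, and let $w\in\frac12T(y)$. By (\ref{G}), $\varphi_{y'}(w)\le2\eta$, and so $\varphi_{y'}(w/2)\le\eta$. Hence $\frac14T(y)\subset T(y')$. If even $y'-y\in\frac18T(y)$, we can exchange $y$ and $y'$, and we get
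\begin{equation}\label{comparable}
\tfrac14T(y)\subset T(y')\subset4T(y).
\end{equation}

Put $\kappa=68\sqrt r$. Choose a maximal family of points $y_i\in B$ for which the sets $S_i=y_i+\kappa^{-1}T(y_i)$ are pairwise disjoint. It is finite, since each $S_i$ has volume at least $c\eta^r$. By John's theorem there are linear maps $A_i$ with
$$
4A_iB\subset T(y_i)\subset4\sqrt r\,A_iB.
$$
Let $\pi_i$ be a subgradient at $y_i$, and let $G_i$ be the corresponding function $G$. Property (ii) and the bounds on $\pi_i$ and on the singular values are clear.

For $y\in B$, the set $y+\kappa^{-1}T(y)$ meets some $S_i$. Two applications of (\ref{comparable}) give $T(y)\subset16T(y_i)$. So $y\in y_i+17\kappa^{-1}T(y_i)\subset E_i$. By (\ref{G}), the convex function $g_i$ takes values in $[0,1]$ on $4B$. It is therefore $1$-Lipschitz on $3B$. This proves (i).

\medskip\noindent
{\em The class $\mathcal C$: proof of (iii).} Let $e_1,\dots,e_r$ be the standard basis and put $t_j(y)=\max\{t:te_j\in T(y)\}$. Then $\eta/2\le t_j(y)\le1$. For $y\in S_i$ we have $T(y)\subset16\sqrt rA_iB$ by (\ref{comparable}). Consequently
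\begin{equation}\label{axis}
\frac1{\ell_i}\le C\max_j\frac1{t_j(y)}\qquad(y\in S_i).
\end{equation}
Fix $j$ and a line parallel to $e_j$, parametrized by arc length $u$. Let $I$ be its intersection with $2B$. Write $t(u)$ for $t_j$ on $I$, and put $I_u=(u-t(u),u+t(u))$. If $u'\in I_u$, then $t(u)\ge\max(|u-u'|,\eta/2)$. Fubini's theorem thus gives, for every finite measure $\mu$ on the line,
\begin{equation}\label{maximal}
\int_I\frac{\mu(I_u)}{t(u)}\,du\le C\log\frac1\eta\ \mu(\R).
\end{equation}
If $t(u)<1$, the second difference of $g$ at $u$ with step $t(u)$ equals $\eta$. So $\eta\le t(u)\,g''(I_u)$, where $g''$ is the second derivative of $g$ along the line in the interior of $3B$, a measure of mass at most $2$. By (\ref{maximal}), $\int_I\eta\,t(u)^{-2}du\le C\log(1/\eta)$. We integrate over all lines and sum over $j$. With (ii) and (\ref{axis}) this gives (iii).

\medskip\noindent
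{\em The class $\mathcal C$: proof of (iv).} Write $\psi=\psi_\xi$ and $W_i=W_i(\xi)$. Let $y\in S_i$ and $w\in T(y)$. Then
$$
0\le G_i(y+w)\le2G_i(y)+\varphi_y(w)\le3\eta
$$
and $y+w-y_i\in CA_iB$. Hence $|\Gamma_ix(y+w)|\le C$, and (\ref{Wlower}) holds at all points of $y+T(y)$.

Consider again a line parallel to $e_j$. On its intersection with $3B$ define
$$
d\mu=\frac{|\psi'(u)|}{\max(\eta,|\psi(u)|)}\,du.
$$
The function $\psi$ is convex or concave, so it has at most two intervals of monotonicity, and $|\psi|\le C$. Therefore $\mu(\R)\le C\log(1/\eta)$. Let $u$ correspond to a point of $S_i$. If $t(u)<1$, the second difference of $\psi$ at $u$ with step $t(u)$ is $\xi_*\eta$. So
$$
\frac\eta{80}\le\int_{I_u}|\psi'|\le C\,W_i\,\mu(I_u).
$$
If $t(u)=1$, we use $\eta\le CW_i$. In both cases
$$
\frac{\eta}{t(u)W_i}\le C+C\,\frac{\mu(I_u)}{t(u)}.
$$
By (\ref{maximal}), the integral of the right side over $I$ is at most $C\log^2(1/\eta)$. Now (iv) follows from (ii) and (\ref{axis}) as before.
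\end{proof}

The next lemma shows that the same normalization works in every exterior power.

\begin{lemma}\label{exterior}
Take the family of Lemma \ref{cover}. For $0\le k\le m$ and every non-zero decomposable $v\in\bigwedge^k\R^m$,
$$
\sum_i\frac{\ell_i^{\,r-k}}{|\Gamma_iv|}\le\frac{C\log^2(1/\eta)}{|v|}.
$$
\end{lemma}

\begin{proof}
Let $|v|=1$, and let $V$ be the subspace that $v$ determines. Note that $|\det\Gamma_i|^{-1}=\eta|\det A_i|$.

For $k=m$ the claim is Lemma \ref{cover}(iii). For $k=m-1$, let $\xi$ be a unit normal of $V$. Then $|\Gamma_iv|=|\det\Gamma_i|\,W_i(\xi)$, and the claim is Lemma \ref{cover}(iv). For $k=0$ it follows from $\ell_i^r\le|\det A_i|$ and Lemma \ref{cover}(ii).

Let $1\le k\le r$. Since $\dim V\le m-2$, there is a unit vector $\xi\perp V$ with $\xi_*=0$. Then $|v\wedge x(y)|\ge|\psi_\xi(y)|$ for all $y$. Fix $i$, and let $\sigma_1\ge\dots\ge\sigma_r=\ell_i$ be the singular values of $A_i$. The map $\Gamma_i^{-1}$ is the product of a map of norm at most $C$ and the block diagonal map with blocks $1,A_i,\eta$. As $c\eta\le\sigma_r\le\sigma_1\le1$, its norm on $\bigwedge^{j+1}\R^m$ is at most $C\sigma_1\cdots\sigma_j$ for $0\le j\le r$. For $y\in S_i$ we have $|\Gamma_ix(y)|\le C$, and so
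$$
|\psi_\xi(y)|\le|v\wedge x(y)|\le C\sigma_1\cdots\sigma_k\,|\Gamma_iv|.
$$
Also $1=|v|\le C\sigma_1\cdots\sigma_{k-1}|\Gamma_iv|$, which gives $\eta\le C\sigma_1\cdots\sigma_k|\Gamma_iv|$. Since $\sigma_1\cdots\sigma_k\,\ell_i^{r-k}\le|\det A_i|$, we arrive at
$$
\frac{\ell_i^{\,r-k}}{|\Gamma_iv|}\le\frac{C\,|\det A_i|}{\max(\eta,|\psi_\xi(y)|)}\qquad(y\in S_i).
$$
We average over $S_i$, sum over $i$ and apply Lemma \ref{transversal}.
\end{proof}

By Lemma \ref{cover}(i) there is $K=K(n,L,\eta)\ge1$ such that all maps $\ell_i\Gamma_i$ and their inverses have norm at most $K$ on all exterior powers. Put $\rho=1/(2K)$. Following \cite[Section 5]{EMM}, we define the height of a lattice $\Lambda$ of full rank in $\R^m$ by
$$
\alpha(\Lambda)=\max_{0\le k\le m}\frac{\rho^{k(m-k)}}{d_k(\Lambda)}.
$$
The lattice need not be unimodular. The use of (\ref{submod}) in the next proof also comes from \cite{EMM}.

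\begin{lemma}\label{height}
Take the family of Lemma \ref{cover}. There is $C_0=C_0(n,L)\ge1$ such that for every lattice $\Lambda$ of full rank in $\R^m$,
$$
\sum_i\ell_i^{\,r}\,\alpha(\ell_i\Gamma_i\Lambda)\le C_0\log^2\frac1\eta\ \alpha(\Lambda).
$$
\end{lemma}

\begin{proof}
For each $k$ fix a primitive sublattice $P_k\subset\Lambda$ of rank $k$ and covolume $d_k(\Lambda)$. Fix $i$, put $\Lambda'=\ell_i\Gamma_i\Lambda$, and write $\cov'(P)=\cov(\ell_i\Gamma_iP)$. There is a primitive $P\subset\Lambda$, of some rank $k$, with $\alpha(\Lambda')=\rho^{k(m-k)}/\cov'(P)$.

We claim that $P=P_k$. If not, $P\cap P_k$ and $P+P_k$ have ranks $k-j$ and $k+j$ with $j\ge1$. Moreover
$$
\cov'(P_k)\le K\cov(P_k)\le K\cov(P)\le K^2\cov'(P).
$$
We apply (\ref{submod}) in $\Lambda'$ and obtain
$$
\alpha(\Lambda')^2\ge\frac{\rho^{2k(m-k)-2j^2}}{d_{k-j}(\Lambda')\,d_{k+j}(\Lambda')}\ge\frac{\rho^{2k(m-k)-2}}{K^2\cov'(P)^2}=4\,\alpha(\Lambda')^2.
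$$
This is a contradiction. Therefore
$$
\sum_i\ell_i^{\,r}\alpha(\ell_i\Gamma_i\Lambda)\le\sum_{k=0}^m\rho^{k(m-k)}\sum_i\frac{\ell_i^{\,r-k}}{\cov(\Gamma_iP_k)},
$$
and Lemma \ref{exterior} completes the proof.
\end{proof}

\subsection{The iteration}

Let $f$ be as in one of the three theorems. Adding an integer to $f$, we may assume $|f(0)|\le1$. Given $\varepsilon>0$, we fix $\eta=\eta(n,L,\varepsilon)$ so small that
\begin{equation}\label{eta}
C_0\log^2(1/\eta)\le\eta^{-\varepsilon/m}.
\end{equation}

We build a tree. A node $\nu$ carries a function $g_\nu$ in $\mathcal C$ or $\mathcal S$, an affine map $a_\nu$ of $\R^r$, a linear map $\Gamma_\nu$ of $\R^m$ and a number $R_\nu\ge1$. At the root these are
$$
\frac{f-f(0)}L,\qquad\mathrm{Id},\qquad(q,p,s)\mapsto\left(q,p,\frac{s-qf(0)}L\right),\qquad1.
$$
To define the children of $\nu$ we apply Lemma \ref{cover} to $g_\nu$. The $i$-th child carries
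$$
(g_\nu)_i,\qquad z\mapsto a_\nu(y_i+A_iz),\qquad\Gamma_i\Gamma_\nu,\qquad R_\nu/\ell_i.
$$
Let $\nu$ have depth $j$. The following facts are immediate by induction.
\begin{itemize}
\item[(a)] $a_\nu(3B)\subset3B$, and $f\circ a_\nu-L\eta^jg_\nu$ is affine on $3B$.
\item[(b)] $a_\nu(B)$ contains a ball of radius $1/R_\nu$, and it is covered by the sets $a_{\nu'}(B)$ of the children $\nu'$.
\item[(c)] If $q>0$ and $p/q=a_\nu(z)$ with $z\in B$, then
$$
\Gamma_\nu(q,p,s)=\left(q,\ qz,\ qg_\nu(z)+\frac{s-qf(p/q)}{L\eta^j}\right).
$$
\item[(d)] $|\det\Gamma_\nu|\ge\eta^{-j}/L$.
\end{itemize}
Put
$$
\Lambda_\nu=\Gamma_\nu\Z^m,\qquad\Phi_\nu=R_\nu^{-r}\,\alpha(R_\nu^{-1}\Lambda_\nu).
$$
The definition of $\alpha$ gives
\begin{equation}\label{dk}
\frac1{d_k(\Lambda_\nu)}\le C_\eta\,\Phi_\nu\,R_\nu^{\,r-k}\qquad(0\le k\le m).
\end{equation}

Let $J\ge0$ be an integer, to be chosen below. We stop each branch at the first node that has $R_\nu\ge Q$ or depth $J$, and call this node a leaf. At the root $\Phi\le C$. By Lemma \ref{height} and (\ref{eta}), the sum of $\Phi$ over the children of $\nu$ is at most $\eta^{-\varepsilon/m}\Phi_\nu$. Hence
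\begin{equation}\label{leaves}
\sum_{\nu\text{ leaf}}\Phi_\nu\le C\eta^{-J\varepsilon/m}.
\end{equation}

A leaf with $R_\nu\ge Q$ has $R_\nu\le C_\eta Q$, because its parent was not a leaf. For such a leaf (\ref{dk}) yields
\begin{equation}\label{small}
\max_{0\le k\le m}\frac{Q^k}{d_k(\Lambda_\nu)}\le C_\eta\Phi_\nu Q^{n-1}.
\end{equation}
A leaf with $R_\nu<Q$ has depth $J$, and for it (\ref{dk}) yields
\begin{equation}\label{large}
\max_{0\le k\le n-1}\frac{Q^k}{d_k(\Lambda_\nu)}\le C_\eta\Phi_\nu Q^{n-1},\qquad\frac{Q^n}{d_n(\Lambda_\nu)}\le C_\eta\Phi_\nu\frac{Q^n}{R_\nu}.
\end{equation}

\begin{proof}[Proof of Theorems \ref{T1} and \ref{T3}]
Let
$$
\Omega=\{(q,p,s)\in\R^m:\ 0<q\le Q,\ p/q\in D,\ |s-qf(p/q)|<\delta\}.
$$
As $\delta\le\frac12$, we have $N_f(Q,\delta)=\#(\Z^m\cap\Omega)$. Also $\vol(\Omega)=\frac2n\vol(D)\delta Q^n$. Let $J$ be the largest integer with $\eta^J\ge\delta/Q$.

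We assign $D$ to the root. If $D_\nu\subset a_\nu(B)$ is assigned to a node that is not a leaf, we give each of its points to the first child $\nu'$ for which $a_{\nu'}(B)$ contains it. The sets $D_\nu$ of the leaves then partition $D$. Each of them is a Boolean combination of at most $C_\eta(1+J)$ convex sets. Let $\Omega_\nu$ be the part of $\Omega$ where $p/q\in D_\nu$, and put
$$
\mathcal E_\nu=\left|\#(\Z^m\cap\Omega_\nu)-\vol(\Omega_\nu)\right|
=\left|\#(\Lambda_\nu\cap\Gamma_\nu\Omega_\nu)-\frac{\vol(\Gamma_\nu\Omega_\nu)}{d_m(\Lambda_\nu)}\right|.
$$
By (c) and the choice of $J$, the set $\Gamma_\nu\Omega_\nu$ lies in the ball of radius $CQ$ about $0$.

If $R_\nu\ge Q$, Lemma \ref{count}(i) and (\ref{small}) give $\mathcal E_\nu\le C_\eta\Phi_\nu Q^{n-1}$.

Let $R_\nu<Q$. The boundary of $\Gamma_\nu\Omega_\nu$ is covered by the boundaries of at most $C_\eta(1+J)$ convex sets of the form $\{0<q\le Q,\ p/q\in E\}$, together with two translates of the graph of $(q,p)\mapsto qg_\nu(p/q)$. This function is $C$-Lipschitz on $\{|p|\le q\}$. So Lemma \ref{count}(ii) and (\ref{large}) give
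$$
\mathcal E_\nu\le C_\eta(1+J)\,\Phi_\nu\left(Q^{n-1}+\frac{Q^n}{R_\nu}\right).
$$
Here $\nu$ has depth $J$, and $\eta^J<\delta/(\eta Q)$. In Theorem \ref{T1}, the oscillation of $g_\nu$ on $B$ is at most $2$. By (a), (b) and Proposition \ref{flat}(i),
$$
1/R_\nu\le\omega_f(2L\eta^J)\le C_\eta\,\omega_f(\delta/Q).
$$
In Theorem \ref{T3} we have $1/R_\nu=\eta^{J/2}\le C_\eta(\delta/Q)^{1/2}$.

We sum over the leaves and use (\ref{leaves}). Since $\eta^{-J}\le Q/\delta$, we have $(1+J)\eta^{-J\varepsilon/m}\le C_\varepsilon(Q/\delta)^\varepsilon$. Both theorems follow.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
For a node $\nu$, let $Z_\nu$ be the image under $\Gamma_\nu$ of the set of all $(q,p,s)\in\Z^m$ with $1\le q\le Q$, $p/q\in a_\nu(B)$ and $s=qf(p/q)$. By (c), $Z_\nu$ lies in the ball of radius $X=CQ$ about $0$. Let $J$ be the least integer with $\eta^{-J}>LX^m$. Then $\eta^{-J\varepsilon/m}\le C_\varepsilon Q^\varepsilon$. By (b) and (\ref{leaves}) it suffices to show that every leaf satisfies
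\begin{equation}\label{Z}
\#Z_\nu\le C_\eta\Phi_\nu Q^{n-1}.
\end{equation}

If $R_\nu\ge Q$, this follows from Lemma \ref{count}(i) and (\ref{small}). Let $R_\nu<Q$, and let $H$ be the linear span of $Z_\nu$. By (d), $\cov(\Lambda_\nu)>X^m$. So $Z_\nu$ does not contain $m$ independent vectors, and $\dim H\le n$. Note that $d_k(\Lambda_\nu\cap H)\ge d_k(\Lambda_\nu)$ for $k\le\dim H$. If $\dim H\le n-1$, then (\ref{Z}) follows from Lemma \ref{count}(i), applied in $H$, and (\ref{large}).

Let $\dim H=n$. The function $F(q,p,s)=qg_\nu(p/q)-s$ is convex on $\{q>0,\ |p|\le q\}$. Thus
$$
U=\{x=(q,p,s)\in H:\ |x|\le X,\ q>0,\ |p|\le q,\ F(x)\le0\}
$$
is convex. It contains $Z_\nu$, and $F=0$ on $Z_\nu$. Suppose that a point of $Z_\nu$ is interior to $U$ relative to $H$. Then $F$ attains its maximum over $U$ at an interior point, so $F=0$ on $U$. It follows that $H$ does not contain the $s$-axis. So $H$ is the graph of a linear function of $(q,p)$, and $g_\nu$ is affine on a non-empty open set. By (a) the same is true of $f$, contrary to the hypothesis.

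Hence $Z_\nu$ lies in the boundary of $U$ relative to $H$. This boundary has measure zero in $H$. Lemma \ref{count}(ii), applied to it in $H$, gives
$$
\#Z_\nu\le C\max_{0\le k\le n-1}\frac{Q^k}{d_k(\Lambda_\nu)}.
$$
Now (\ref{large}) gives (\ref{Z}).
\end{proof}

\end{document}
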